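# Amenable permutation groups with a unique invariant mean: an independence theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rosenblatt and Talagrand asked in 1981 whether an amenable group can act on an infinite set with a unique invariant mean. Under the continuum hypothesis there is such an action on ℕ. We prove that after adding at least $\aleph_2$ Cohen reals, every action of an amenable group on ℕ has $2^{2^{\aleph_0}}$ invariant means. Hence the question for countable sets is independent of ZFC. Consistently, every action of an amenable group on a set of infinite regular cardinality has the largest possible number of invariant means. In contrast, if $0^\#$ does not exist, every uncountable strong limit cardinal of countable cofinality carries an action of a locally finite group with a unique invariant mean.

## 1. Introduction

A *mean* on a set $X$ is a finitely additive probability measure on all subsets of $X$. An infinite set carries at most $2^{2^{|X|}}$ means. "Amenable" always means amenable as a discrete group. Quotients of amenable groups are amenable, so we may assume that an acting group is a subgroup of $\operatorname{Sym}(X)$.

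### Previous results

Chou [1] proved that an infinite amenable group $G$ acting on itself has $2^{2^{|G|}}$ invariant means. Rosenblatt and Talagrand [11] obtained $2^{2^{|X|}}$ invariant means for actions of amenable groups on infinite sets with $|G|\le |X|$. They asked whether, for a larger amenable group, the invariant mean can be unique. The best results on this question were the following.

* Krasa [10] proved that it is never unique if $G$ is solvable.
* Yang [13], assuming CH, constructed a locally finite subgroup of $\operatorname{Sym}(\mathbb N)$ with a unique invariant mean. Foreman [5, 6] obtained this from Martin's axiom.
* Foreman [5, 6] proved that no analytic amenable subgroup of $\operatorname{Sym}(\mathbb N)$ has a unique invariant mean. He also proved that, in the Cohen model, no *locally finite* subgroup has one.
* Kalajdzievski and Steprāns [9] extended the last result to groups satisfying a slow growth condition or a weakened solvability condition.

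It remained open whether ZFC proves that some amenable group acts on ℕ with a unique invariant mean. This is the main question in Steprāns's lectures [12, Lecture IV] and the subject of [9]. It is also recorded as open by Cornulier [2].

### New results

A set $T\subseteq X$ is *thick* if for every finite $F\subseteq G$ there is $x\in X$ with $Fx\subseteq T$. Two means are *orthogonal* if some set has measure $1$ for one and $0$ for the other.

For infinite regular $\mu$, let $\operatorname{Add}(\mu,\kappa)$ be the poset of partial functions from $\kappa\times\mu$ to $\mu$ of size less than $\mu$. Coding each value $\gamma$ by the block $0^\gamma1$ shows that it is equivalent to the usual two-valued version. For $\mu=\omega$ it adds $\kappa$ Cohen reals.

**Theorem A.** *Let $\mu$ be an infinite regular cardinal with $\mu^{<\mu}=\mu$. Let $\lambda\ge\mu$ and $\kappa\ge\lambda^{++}$ be cardinals. After forcing with $\operatorname{Add}(\mu,\kappa)$, the following holds. Whenever an amenable group acts on a set $X$ of cardinality $\lambda$, the set $X$ can be partitioned into $\mu$ thick sets, and there are $2^{2^\mu}$ pairwise orthogonal invariant means.*

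Taking $\mu=\lambda=\omega$ and using Yang's theorem, we obtain the main result.

**Corollary.** *After adding at least $\aleph_2$ Cohen reals to any model of ZFC, every action of an amenable group on ℕ has exactly $2^{2^{\aleph_0}}$ invariant means. If ZFC is consistent, the statement "some amenable group acts on ℕ with a unique invariant mean" is therefore independent of ZFC.*

All regular cardinals can be treated in one model.

**Theorem B.** *Assume GCH, and force with the Easton product of the posets $\operatorname{Add}(\mu,\mu^{++})$ over all infinite regular $\mu$. In the extension, every action of an amenable group on a set $X$ of infinite regular cardinality has exactly $2^{2^{|X|}}$ invariant means.*

The method also gives a ZFC theorem. It strengthens Foreman's theorem on analytic groups, and Krasa's theorem for countable sets, from non-uniqueness to the exact count.

**Theorem C.** *If $G\le\operatorname{Sym}(\mathbb N)$ is analytic and amenable, or is solvable, then ℕ can be partitioned into infinitely many thick sets, and $G$ has exactly $2^{2^{\aleph_0}}$ invariant means on ℕ.*

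The word "regular" cannot be deleted from Theorem B. Shelah's principle $\mathrm{ADS}_\lambda$ asserts that there are unbounded sets $a_\xi\subseteq\lambda$ $(\xi<\lambda^+)$ with the following property: for each $\xi<\lambda^+$, the sets $a_\eta$ $(\eta<\xi)$ can be made pairwise disjoint by removing a bounded set from each.

**Theorem D.** *Let $\lambda$ be an uncountable strong limit cardinal of countable cofinality. Suppose that $2^\lambda=\lambda^+$ and $\mathrm{ADS}_\lambda$ holds. Then some locally finite group acts on a set of cardinality $\lambda$ with a unique invariant mean.*

If $0^\#$ does not exist, Jensen's covering theorem gives $2^\lambda=\lambda^+$ and $\square_\lambda$ for every singular strong limit $\lambda$ [4, Chapter V]. Moreover, $\square_\lambda$ implies $\mathrm{ADS}_\lambda$ [3]. So the statement that no amenable group acts on *any* infinite set with a unique invariant mean implies that $0^\#$ exists. We do not decide whether that statement is consistent relative to large cardinals. In the model of Theorem B built over $L$, the least size of an infinite set carrying such an action is exactly $\aleph_\omega$.

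### Method

Our final counting step (Lemma 1(b)) follows Hopfensperger's approach to counting invariant means [7], which develops ideas of Chou and Yang. He translates Følner sets one at a time away from the small set already used. This makes them disjoint, and then distinct ultrafilters give distinct limit means.

When $|G|>|X|$ there are too many Følner sets to do this in $X$. We instead work with forcing conditions, for finitely many generic colourings of $X$ at a time (Proposition 3). This shows that some generic colouring has a translate of every Følner set inside every colour class. The count by orthogonality and ultrafilters then applies. Passing to mutually generic coordinates is a standard device, also used in Foreman's argument. Our argument needs no assumption on the group beyond amenability.

Standard facts about forcing can be found in [8].

## 2. Thick sets and orthogonal means

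Part (b) of the first lemma is the orthogonality argument of [7].

**Lemma 1.** *Let an amenable group $G$ act on $X$.*

*(a) Every thick set has measure $1$ for some invariant mean.*

*(b) If $X$ contains $\mu$ pairwise disjoint thick sets, with $\mu$ infinite, then there are $2^{2^\mu}$ pairwise orthogonal invariant means.*

*Proof.* (a) Let $T$ be thick and let $(\Phi_j)$ be a left Følner net in $G$. Choose $x_j$ with $\Phi_jx_j\subseteq T$, and put
$$\nu_j(A)=\frac{|\{g\in\Phi_j:gx_j\in A\}|}{|\Phi_j|}.$$
Then $\nu_j(T)=1$. For $h\in G$ and $A\subseteq X$,
$$|\nu_j(h^{-1}A)-\nu_j(A)|\le \frac{|h\Phi_j\mathbin\triangle\Phi_j|}{|\Phi_j|}\longrightarrow0.$$
Any cluster point of $(\nu_j)$ is as required.

(b) Let $T_\gamma$ $(\gamma<\mu)$ be disjoint thick sets, and choose invariant means $\nu_\gamma$ with $\nu_\gamma(T_\gamma)=1$. For an ultrafilter $p$ on $\mu$, the formula $\nu_p(A)=p\text{-}\lim_\gamma\nu_\gamma(A)$ defines an invariant mean. For $E\subseteq\mu$, the value $\nu_p(\bigcup_{\gamma\in E}T_\gamma)$ is $1$ if $E\in p$ and $0$ otherwise. Thus distinct ultrafilters give orthogonal means. By Pospíšil's theorem there are $2^{2^\mu}$ ultrafilters on $\mu$. ∎

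**Lemma 2.** *Let an amenable group $\Gamma$ act on $X$, and let $l\ge1$. For $i=0,\dots,l$, let $A_i\subseteq X$ and $F_i\subseteq\Gamma$ satisfy $|F_i|\le l$ and $F_ix\cap A_i\neq\emptyset$ for all $x\in X$. Then the set*
$$T=\{x\in X: x\in A_i\text{ for at most one }i\}$$
*is not thick for $\Gamma$.*

*Proof.* Otherwise there is a $\Gamma$-invariant mean $\nu$ with $\nu(T)=1$, and then $\sum_i\nu(A_i)\le1$. But $X=\bigcup_{g\in F_i}g^{-1}A_i$, so $\nu(A_i)\ge1/l$ for each of the $l+1$ indices. This is a contradiction. ∎

## 3. Disjointifying generic colourings

Let $M_0\subseteq M$ be transitive models of ZFC, or of a sufficiently large finite fragment. In $M_0$, let $\mu$ be an infinite cardinal and $X$ a set with $|X|\ge\mu$.

Call a subset of $X$ *small* if it belongs to $M_0$ and has size less than $\mu$ there. Finite sets are small, finite unions of small sets are small, and $X$ is not small. Let $Q$ be the poset of all functions in $M_0$ from a small set to $\mu$, ordered by reverse inclusion. We identify a $Q$-generic filter with its union, which is a colouring $X\to\mu$.

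**Proposition 3.** *Let $l\ge1$, and let $(c_0,\dots,c_l)$ be $Q^{l+1}$-generic over $M$. Assume:*

*(∗) every permutation of $X$ in $M[c_0,\dots,c_l]$ maps each small set into a small set.*

*For each $i\le l$, let $\gamma_i<\mu$, and let $F_i\in M[c_i]$ be a set of at most $l$ permutations of $X$ such that*
$$F_ix\not\subseteq c_i^{-1}(\gamma_i)\qquad\text{for all }x\in X.$$
*Then the group $\Gamma$ generated by $F_0\cup\dots\cup F_l$ is not amenable.*

*Proof.* Put $A_i=\{x:c_i(x)\ne\gamma_i\}$, and let $T$ be the set of points lying in at most one $A_i$. By Lemma 2, it suffices to prove that $T$ is thick for $\Gamma$.

List the elements of the sets $F_i$ and their inverses as $g_1,\dots,g_r$, with $g_j\in M[c_{i(j)}]$. Choose a $Q$-name $\dot g_j\in M$ for $g_j$, always to be interpreted using coordinate $i(j)$. By (∗), the generic filter contains a condition $p^*$ such that, for each $j$, its coordinate $p^*_{i(j)}$ forces:

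> $\dot g_j$ is a permutation of $X$ whose inverse maps each small set into a small set.

Fix $n$. We show, working in $M$, that every $p=(p_0,\dots,p_l)\le p^*$ has an extension which forces, for some $x\in X$, that
$$wx\in\dot T\quad\text{for every product $w$ of at most $n$ of the $\dot g_j$.}\tag{1}$$
By genericity, and since $n$ is arbitrary, this proves that $T$ is thick.

Let $E_0=\bigcup_i\operatorname{dom}p_i$, a small set. Call $q\le p$ *separated* if for each $y\notin E_0$ there is at most one $i$ such that $y\in\operatorname{dom}q_i$ and $q_i(y)\ne\gamma_i$. The condition $p$ itself is separated.

*Claim. If $q$ is separated, $i\le l$, and $D\subseteq Q$ is dense below $p_i$, then there is a separated $q'\le q$ with $q'_i\in D$.*

Let $Y$ be the union of the domains of $q_0,\dots,q_l$. First extend $q_i$ by giving it the value $\gamma_i$ on $Y\setminus\operatorname{dom}q_i$. Then extend the result to some $q_i'\in D$. Leave the other coordinates unchanged. A new point at which $q_i'$ differs from $\gamma_i$ lies outside $Y$, so it lies in the domain of no other coordinate. This proves the claim.

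Each $\dot g_j$ involves only one coordinate. Hence $nr$ applications of the claim give small sets $E_0\subseteq E_1\subseteq\dots\subseteq E_n$ and a separated condition forcing
$$\dot g_j^{-1}[E_k]\subseteq E_{k+1}\qquad(1\le j\le r,\ k<n).$$
Choose $x\in X\setminus E_n$. This condition forces $wx\notin E_0$ for all $w$ as in (1).

Now apply the claim finitely many more times. First decide the values $\dot g_j(x)$, then the values of all the $\dot g_j$ at those points, and so on for $n$ rounds. We obtain a separated condition $q$ deciding $wx$ for every $w$ as in (1). The decided values form a finite set $R$ disjoint from $E_0$.

Finally, extend each $q_i$ by giving it the value $\gamma_i$ on $R\setminus\operatorname{dom}q_i$. The resulting condition is separated, and all its coordinates are defined on $R$. It therefore forces $R\subseteq\dot T$, which is (1). ∎

## 4. Proofs of Theorems A, B and C

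### Proof of Theorem A

Let $V$ be the ground model. The forcing is $\mu^+$-c.c., adds no new sequences of ordinals of length less than $\mu$, and preserves cardinals and cofinalities.

We may take $X=\lambda$. Using a bijection between $\kappa\times\mu$ and $\kappa\times\lambda$ in $V$, regard the generic object $H$ as a sequence of colourings $c_\alpha:\lambda\to\mu$ $(\alpha<\kappa)$. Write $H{\restriction}S$ for $(c_\alpha)_{\alpha\in S}$.

Every permutation of $\lambda$ in $V[H]$ has a name built from $\lambda$ antichains. Each antichain has size at most $\mu$, and each condition mentions fewer than $\mu$ coordinates. Consequently:

> (2) Every finite set of permutations of $\lambda$ belongs to $V[H{\restriction}S]$ for some $S\subseteq\kappa$ with $S\in V$ and $|S|\le\lambda$.

Work in $V[H]$, and let $G\le\operatorname{Sym}(\lambda)$ be amenable. By Lemma 1(b), it is enough to find $\alpha$ such that $c_\alpha^{-1}(\gamma)$ is thick for every $\gamma<\mu$.

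Suppose there is no such $\alpha$. For each $\alpha<\lambda^{++}$, choose $\gamma_\alpha<\mu$ and a finite set $F_\alpha\subseteq G$ such that $F_\alpha x\not\subseteq c_\alpha^{-1}(\gamma_\alpha)$ for all $x$. Choose a set $S_\alpha$ for $F_\alpha$ as in (2).

If $\operatorname{cf}\alpha=\lambda^+$, then $\sup(S_\alpha\cap\alpha)<\alpha$. By Fodor's lemma, there are a stationary set $I\subseteq\lambda^{++}$, an ordinal $\beta<\lambda^{++}$ and an integer $l\ge1$ such that
$$\sup(S_\alpha\cap\alpha)=\beta\quad\text{and}\quad |F_\alpha|=l\qquad(\alpha\in I).$$
Choose $\alpha_0<\dots<\alpha_l$ in $I$ with $\alpha_0>\beta$ and with $\alpha_j>\sup(S_{\alpha_i}\cap\lambda^{++})$ whenever $i<j$. Then
$$\alpha_i\notin S_{\alpha_j}\qquad(i\ne j).\tag{3}$$

Let $M_0=V$ and $M=V[H{\restriction}(\kappa\setminus\{\alpha_0,\dots,\alpha_l\})]$. By the product lemma, $(c_{\alpha_0},\dots,c_{\alpha_l})$ is $Q^{l+1}$-generic over $M$. By (3), $F_{\alpha_i}\in M[c_{\alpha_i}]$ for each $i$. Condition (∗) holds because no new sequences of ordinals of length less than $\mu$ have been added.

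Proposition 3 now shows that $G$ has a non-amenable subgroup, a contradiction. ∎

### Proof of Theorem B

We use the following standard properties of this Easton product over a model $V$ of GCH [8, Chapter 15]. It preserves cardinals and cofinalities. For each infinite regular $\mu$ it factors as
$$P^{<\mu}\times\operatorname{Add}(\mu,\mu^{++})\times P^{>\mu}.$$
The product of the first two factors is $\mu^+$-c.c. If $K\times H$ is its generic filter, then every function $\mu\to\mu$ in the full extension belongs to $V[K][H]$.

Fix $\mu$, and let $c_\alpha:\mu\to\mu$ $(\alpha<\mu^{++})$ be the colourings given by $H$. By the chain condition, every finite set of permutations of $\mu$ in the full extension belongs to $V[K][H{\restriction}S]$ for some $S\in V$ with $|S|\le\mu$.

Let $G\le\operatorname{Sym}(\mu)$ be an amenable group in the full extension, and suppose that every $c_\alpha$ has a colour class that is not thick. In the full extension, choose $F_\alpha$, $S_\alpha$ and $\alpha_0,\dots,\alpha_l$ exactly as in the previous proof, with $\lambda=\mu$. Put
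$$M_0=V,\qquad M=V[K][H{\restriction}(\mu^{++}\setminus\{\alpha_0,\dots,\alpha_l\})].$$
Again $(c_{\alpha_i})_{i\le l}$ is $Q^{l+1}$-generic over $M$, and $F_{\alpha_i}\in M[c_{\alpha_i}]$.

Since $\mu$ remains regular, the image of a small set under any permutation of $\mu$ is contained in an ordinal below $\mu$. Such an ordinal is a small set, so (∗) holds. Proposition 3 contradicts the amenability of $G$.

Thus $\mu$ can be partitioned into $\mu$ thick sets. Lemma 1(b) gives $2^{2^\mu}$ invariant means, which is also the upper bound. ∎

### Proof of Theorem C

Let $G$ be analytic and amenable. Let $M_0=M$ be a countable transitive model of a sufficiently large fragment of ZFC containing a code for $G$. Take $X=\mu=\omega$. The small sets are then the finite sets, so (∗) is automatic.

Let $c$ be $Q$-generic over $M$. We claim that every colour class of $c$ is thick. If not, then for some $\gamma$ and $l$,
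$$\exists g_1,\dots,g_l\in G\ \ \forall x\in\omega\ \ \exists j\quad c(g_jx)\ne\gamma.$$
This is a $\Sigma^1_1$ statement about $c$ and the code for $G$. By Mostowski absoluteness it holds in $M[c]$, so some $p\in Q$ forces it over $M$.

Choose $(c_0,\dots,c_l)$ generic for $Q^{l+1}$ over $M$, with every $c_i$ extending $p$. Each $M[c_i]$ contains witnesses for the corresponding statement about $c_i$. These witnesses belong to $G$ by upward absoluteness. Proposition 3 gives a contradiction, which proves the claim. Lemma 1(b) gives the count.

If $G$ is solvable, its closure in the Polish group $\operatorname{Sym}(\mathbb N)$ is solvable and closed, hence amenable and analytic. A set that is thick for the closure is thick for $G$. ∎

## 5. Unique means at singular cardinals

We now prove Theorem D. As in the constructions on ℕ (see [6, 12]), we make an ultrafilter the only invariant mean by using involutions that move the complement of each of its members into that member. On ℕ, the interactions between these involutions can be controlled modulo finite sets by taking pseudo-intersections. Here we control them by the selection lemma below and by $\mathrm{ADS}_\lambda$.

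### 5.1. The set and the ultrafilter

Choose infinite cardinals $\theta_0<\theta_1<\cdots$ with supremum $\lambda$, such that $\theta_m=2^{\rho_m}$ for some $\rho_m\ge\theta_{m-1}$ whenever $m\ge1$. Then
$$\theta_m^{\theta_{m-1}}=\theta_m,\qquad \operatorname{cf}\theta_m>\theta_{m-1}.$$

For $m\ge1$, let $Z_m$ be the set of nonempty finite words in the alphabet $\theta_m$. Let $X$ be the *disjoint* union of the sets $Z_m$. Elements of $Z_m$ have *level* $m$. Write $X_{<m}$ for the union of the levels below $m$. Then $|X|=\lambda$ and $|X_{<m}|\le\theta_{m-1}$.

A word *extends* each of its prefixes, including itself. A set $S\subseteq Z_m$ is *dense above* $t\in Z_m$ if every extension of $t$ has an extension in $S$. It is *nowhere dense* if it is dense above no $t$. A finite union of nowhere dense sets is nowhere dense.

Consider the ideal on $Z_m$ generated by the nowhere dense sets and by the sets whose words have at most $\theta_{m-1}$ different first letters. It is proper, because a nowhere dense set cannot contain all words with a given first letter. Choose an ultrafilter $U_m$ on $Z_m$ disjoint from this ideal. It has the following properties.

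* **(U1)** If $S\in U_m$ and $E\subseteq\theta_m$ has size at most $\theta_{m-1}$, then $S$ is dense above some word whose first letter is not in $E$.
* **(U2)** For each letter $a<\theta_m$, the set of words containing $a$ belongs to $U_m$.
* **(U3)** No set of size at most $\theta_{m-1}$ belongs to $U_m$.

For (U1), remove from $S$ the words with first letter in $E$. The remainder lies in $U_m$, so it is dense above some word, whose first letter cannot be in $E$. For (U2), note that the words omitting $a$ form a nowhere dense set. Property (U3) is immediate.

Fix a nonprincipal ultrafilter $W$ on the positive integers, and define an ultrafilter on $X$ by
$$U=\{B\subseteq X:\{m:B\cap Z_m\in U_m\}\in W\}.$$

### 5.2. A selection lemma

**Lemma 4.** *For each $m\ge1$ there is a family $\mathcal H_m$ of injections from subsets of $X_{<m}$ into $Z_m$ with the following properties.*

*(a) For $h,h'\in\mathcal H_m$, there is at most one pair $(x,x')$ with $x\ne x'$ and $h(x)=h'(x')$.*

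*(b) If $Y\subseteq X_{<m}$ and $S_x\in U_m$ for each $x\in Y$, then some $h\in\mathcal H_m$ has domain $Y$ and satisfies $h(x)\in S_x$ for all $x\in Y$.*

*Proof.* Let $\mathcal K$ be the set of all functions from subsets of $X_{<m}$ into $Z_m$. Then $|\mathcal K|\le\theta_m$. For each $k\in\mathcal K$, the letters occurring in the values of $k$ form a bounded subset of $\theta_m$. By recursion, choose distinct letters $\sigma(k)<\theta_m$ $(k\in\mathcal K)$ such that $\sigma(k)$ exceeds every letter occurring in a value of $k$. Let $r_k(x)$ be the word $k(x)$ followed by the letter $\sigma(k)$.

Call $k\in\mathcal K$ *sparse* if:

1. the words $k(x)$ have distinct first letters for distinct $x$;
2. for each $k'\in\mathcal K$, there is at most one $x$ such that $k(x)$ extends a word of the form $r_{k'}(x')$.

Let $\mathcal H_m$ consist of the functions $h$ for which there is a sparse $k$ with the same domain such that $h(x)$ extends $r_k(x)$ for all $x$. These functions are injective by condition 1.

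(a) Let $k,k'$ be witnesses for $h,h'$. If $k=k'$, then $h(x)=h'(x')$ implies $x=x'$, by comparing first letters. Otherwise we may assume $\sigma(k')<\sigma(k)$.

Suppose $h(x)=h'(x')$. Then one of $r_k(x)$ and $r_{k'}(x')$ is a prefix of the other. The letter $\sigma(k)$ does not occur in $r_{k'}(x')$, so $r_{k'}(x')$ must be a prefix of $k(x)$. By condition 2 there is at most one such $x$. It determines $x'$, since $h'$ is injective.

(b) Well-order $Y$, and define $k(x)$ by recursion. Let $E_x$ consist of:

* the first letters of the words $k(y)$ with $y<x$;
* the first letters of all values of those $k'\in\mathcal K$ for which $\sigma(k')$ occurs in some $k(y)$ with $y<x$.

Since $\sigma$ is injective, $|E_x|\le\theta_{m-1}$. By (U1), choose a word $k(x)$ with first letter outside $E_x$ such that $S_x$ is dense above $k(x)$.

Condition 1 holds by construction. For condition 2, suppose that $k(y)$ extends some $r_{k'}(y')$ and that $y<x$. Then $\sigma(k')$ occurs in $k(y)$. So the first letter of $k(x)$ differs from that of every $r_{k'}(x')$, and $k(x)$ extends none of these words.

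Thus $k$ is sparse. By density, we can choose $h(x)\in S_x$ extending $r_k(x)$ for each $x$. ∎

### 5.3. The group

Let $(a_\xi)_{\xi<\lambda^+}$ witness $\mathrm{ADS}_\lambda$. By shrinking, we may assume that each $a_\xi$ is cofinal in $\lambda$ and has order type $\omega$. Thus $a_\xi\cap\theta_m$ is finite for every $m$. By $\mathrm{ADS}_\lambda$, for each $\xi<\lambda^+$ there is an injection
$$e_\xi:\xi\to\lambda\qquad\text{with }e_\xi(\eta)\in a_\eta\text{ for all }\eta<\xi.$$

Since $2^\lambda=\lambda^+$, we may write $U=\{B_\xi:\xi<\lambda^+\}$. By recursion on $\xi$ we construct injections
$$h_\xi:X\setminus B_\xi\longrightarrow B_\xi$$
that strictly increase levels. Any such map satisfies
$$|\operatorname{ran}h_\xi\cap Z_m|\le\theta_{m-1}\qquad(m\ge1).\tag{4}$$

Suppose $h_\eta$ has been defined for all $\eta<\xi$. For $x\notin B_\xi$, put
$$B_\xi(x)=B_\xi\cap\bigcap\{B_\eta:\eta<\xi\text{ and the letter }e_\xi(\eta)\text{ occurs in }x\}.$$
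This is a finite intersection, so it belongs to $U$. Choose $m=m(x)$, greater than the level of $x$, with $B_\xi(x)\cap Z_m\in U_m$. Let $S_x$ be the set of $z\in Z_m$ such that:

* **(H1)** $z\in B_\xi(x)$;
* **(H2)** $z$ contains every letter of $x$ and every element of $a_\xi\cap\theta_m$;
* **(H3)** $z\notin\operatorname{ran}h_\eta$ whenever $\eta<\xi$ and $e_\xi(\eta)<\theta_{m-1}$.

Condition (H2) requires finitely many letters. By (4), condition (H3) excludes at most $\theta_{m-1}$ words. Hence $S_x\in U_m$, by (U2) and (U3).

For each $m$, apply Lemma 4(b) to the sets $S_x$ with $m(x)=m$. Let $h_\xi$ be the union of the resulting maps. It is injective, since different $m$ give targets on different levels.

Let $g_\xi$ be the permutation that exchanges $x$ and $h_\xi(x)$ for each $x\notin B_\xi$ and fixes all other points. Let $G$ be the group generated by all the $g_\xi$.

**Lemma 5.** *The group $G$ is locally finite.*

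*Proof.* Fix $t\subseteq\lambda^+$ of finite size $n\ge1$. Consider the directed graph on $X$ with arrows $x\to h_\xi(x)$ for $\xi\in t$ and $x\notin B_\xi$. Its connected components, ignoring directions, are the orbits of $G_t=\langle g_\xi:\xi\in t\rangle$. Choose $N\ge1$ such that $e_\xi(\eta)<\theta_{N-1}$ for all $\eta<\xi$ in $t$.

*Step 1: only finitely many vertices have two distinct predecessors.* By (H3), the ranges of the maps $h_\xi$ $(\xi\in t)$ are pairwise disjoint on levels at least $N$. On each lower level, Lemma 4(a) allows at most one such vertex for each pair of indices in $t$.

*Step 2: directed paths have at most $N+n^2$ arrows.* Arrows increase levels. So it suffices to show $L\le n^2$ for a path $x_0\to\dots\to x_L$ whose vertices all have level at least $N$. Write $x_j=h_{\xi_j}(x_{j-1})$. Consecutive labels $\xi_j,\xi_{j+1}$ are distinct, since $x_j\in B_{\xi_j}$.

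Suppose that $\xi_{j+1}<\xi_j$, and that $\xi_{j+1}=\xi_i$ for some $i<j$. Put $\eta=\xi_i$ and $\xi=\xi_j$. The letter $e_\xi(\eta)$ belongs to $a_\eta\cap\theta_{N-1}$. By (H2), it occurs in $x_i$ and in every later vertex of the path, in particular in $x_{j-1}$. By (H1), $x_j\in B_\eta$. But $x_j$ lies in the domain $X\setminus B_\eta$ of $h_\eta$, a contradiction.

Thus, whenever the sequence of labels decreases, it passes to a label not used before. This happens at most $n-1$ times. The sequence therefore consists of at most $n$ strictly increasing runs, each of length at most $n$. Hence $L\le n^2$.

*Step 3: the group $G_t$ is finite.* Delete the finitely many arrows entering the vertices from Step 1. In the remaining graph, every vertex has at most one predecessor and at most $n$ successors. By Step 2, each component is a rooted tree of depth at most $N+n^2$. These components have bounded size, and restoring finitely many arrows preserves boundedness.

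So for some $d$, all orbits of $G_t$ have at most $d$ elements. A finitely generated group has only finitely many homomorphisms to $\operatorname{Sym}(d)$. The intersection of their kernels has finite index in $G_t$ and acts trivially on every orbit, so it is trivial. Hence $G_t$ is finite. ∎

### 5.4. Proof of Theorem D

Let $\delta_U$ be the $\{0,1\}$-valued mean given by $U$. By (4) and (U3), $\operatorname{ran}h_\xi\notin U$. Thus $g_\xi$ fixes pointwise the set $B_\xi\setminus\operatorname{ran}h_\xi$, which belongs to $U$. It follows that $\delta_U$ is $G$-invariant.

We have $X=B_\xi\cup g_\xi B_\xi$ for every $\xi$. Therefore every invariant mean $\nu$ satisfies
$$s(\nu):=\inf_{B\in U}\nu(B)\ge\tfrac12.\tag{5}$$
Suppose that $s(\nu)<1$. Then
$$\nu'=\frac{\nu-s(\nu)\delta_U}{1-s(\nu)}$$
is nonnegative on every set, so it is an invariant mean. But $s(\nu')=0$, contradicting (5).

Hence $s(\nu)=1$, which means $\nu=\delta_U$. By Lemma 5, $G$ is a locally finite group acting on a set of cardinality $\lambda$ with a unique invariant mean. ∎
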